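# Monotone viscous mean field games need not have classical solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** A main application of maximal regularity for viscous Hamilton–Jacobi equations is the smoothness of mean field games with coupling $m^r$. It is known for $r\lesssim 1/d$ and has been conjectured for all $r>0$. We show that it fails. For every growth exponent $\gamma>1$ there is $N$ such that, whenever $d\ge N$ and $r\ge N/d$, some ergodic game and some time-dependent game on $\mathbb T^d$, with smooth data and a smooth strictly convex Hamiltonian, have no classical solution. For $\gamma=2$ the Hessian of the Hamiltonian can be arbitrarily close to the identity.

## 1. Introduction

Let $r>0$, and let $H$ be convex and grow like $|p|^\gamma$, with $\gamma>1$. Write $\gamma'=\gamma/(\gamma-1)$. On $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ we consider the ergodic and time-dependent systems of Lasry and Lions [LL]:

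$$
\begin{cases}\lambda-\Delta u+H(Du)+\mathbf b(x)\cdot Du=m^r+V(x),\\ \Delta m+\operatorname{div}\big(m(DH(Du)+\mathbf b)\big)=0,\qquad m\ge0,\quad \int m=1,\end{cases}\tag{E}
$$

$$
\begin{cases}-u_t-\Delta u+H(Du)=m^r+V(x,t),& u(T)=u_T,\\ m_t-\Delta m-\operatorname{div}(m\,DH(Du))=0,& m(0)=m_0.\end{cases}\tag{P}
$$

A solution is *classical* if it lies in $C^2(\mathbb T^d)$, respectively $C^{2,1}(\mathbb T^d\times[0,T])$.

### Previous results

The coupling is increasing, and weak solutions exist with no restriction on $r$ [P, CGPT]. For purely quadratic $H$, the Hopf–Cole transform gives classical solutions for all $r$ and $d$ [CLLP]. For general Hamiltonians in large dimension, the best results rest on maximal regularity [CG1, CG2, C].

* Goffi and Pediconi [GP] obtain classical solutions of the ergodic problem for $r<\frac{\gamma'}{d-2-\gamma'}$. Kong [K] obtains variational solutions with critical integrability at the endpoint, for $H=|p|^\gamma$ and $\gamma>2$.
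* Cirant and Goffi [CG2], extending work of Gomes, Pimentel and Sánchez-Morgado, obtain classical solutions of the time-dependent problem for $r<\frac{\gamma' d}{(d-2)(d+2-\gamma')}$ when $\frac{d+2}{d+1}<\gamma\le2$. For $\gamma>2$, Cirant's estimate [C] gives the range $r<\frac{\gamma'[(d+2)(\gamma-1)-2]}{(d+2-\gamma')[d(\gamma-1)-2]}$; see [G]. Kong and Zeng [KZ] recently proved the endpoint case of that estimate for equi-integrable sources.

All these thresholds are asymptotic to $\gamma'/d$. The conjecture that no restriction on $r$ is needed appears in [CG2]. Goffi's 2026 survey [G] lists the question as open for both systems, and expects smoothness for all $r$ and $d$ when $H$ has quadratic growth.

### New results

Fix a smooth radial function $H_\gamma$, with profile independent of $d$, that has positive definite Hessian and equals $|p|^\gamma/\gamma$ for $|p|\ge1$. For $\gamma=2$ take $|p|^2/2$.

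**Theorem 1.** *Let $\gamma>1$ and $0<\eta<1$. There is $N=N(\gamma,\eta)$ such that, for every $d\ge N$ and every $r\ge N/d$, there is $H\in C^\infty(\mathbb R^d)$ with*
$$(1-\eta)D^2H_\gamma\le D^2H\le(1+\eta)D^2H_\gamma\tag{1.1}$$
*for which the following hold.*

*(a) There are smooth $\mathbf b$ and $V$ such that (E) has no classical solution. It has a distributional solution with $\int (m^{1+r}+m|Du|^\gamma)<\infty$ and $m\notin L^\infty$.*

*(b) There are $T>0$, $V\in C^\infty(\mathbb T^d\times[0,T])$, $u_T\in C^\infty(\mathbb T^d)$ and a smooth positive probability density $m_0$ such that (P) has no classical solution.*

The Hamiltonian $H(p)+\mathbf b(x)\cdot p-V(x)$ satisfies the standard hypotheses (H) and (H2) of [CG2, G]. So part (a) answers the ergodic question negatively, and shows that the threshold $\gamma'/(d-2-\gamma')$ is sharp up to a factor independent of $d$. The theorem includes the linear coupling $r=1$ with $\|D^2H-I\|\le\eta$.

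The constant $N$ is not computed. We do not decide the case of the exactly isotropic Hamiltonian $|p|^\gamma$ with $\gamma\neq2$, nor that of (P) with time-independent $V$.

Both parts come from a scale-invariant singular solution. Let $J=\operatorname{diag}(-I_n,I_n)$, and for $h:[-1,1]\to\mathbb R$ put
$$H^h(p)=|p|^\gamma\,h\big(Jp\cdot p/|p|^2\big).$$

**Theorem 2.** *Let $\gamma>1$ and $\eta>0$. If $n$ and $rn$ are large enough in terms of $\gamma$ and $\eta$, there are $h\in C^\infty[-1,1]$ with $\|h-1/\gamma\|_{C^2}<\eta$ and $u,m\in C^\infty(\mathbb R^{2n}\setminus\{0\})$ solving*
$$-\Delta u+H^h(Du)=m^r,\qquad \Delta m+\operatorname{div}\big(m\,DH^h(Du)\big)=0.\tag{1.2}$$
*The density $m$ is positive and homogeneous of degree $-\gamma'/r$. The gradient $Du$ is homogeneous of degree $1-\gamma'$, and $z\cdot Du(z)<0$.*

Here $m^r$ lies in weak $L^{2n/\gamma'}$ but not in $L^{2n/\gamma'}_{\rm loc}$, the endpoint space for elliptic maximal regularity. For $\gamma>2$, the function $u$ is Hölder continuous with the critical exponent $\frac{\gamma-2}{\gamma-1}$, but is not little-Hölder. Thus a monotone coupling can itself produce the kind of concentration that [K, KZ] exclude by assuming equi-integrability.

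### Method

Symmetry reduces (1.2) to an ODE system that is singularly perturbed as $n\to\infty$ (§2). We solve the limit problem (§3), then adjust $h$ to get an exact solution (§4). Building a convex function around a homogeneous solution is an idea from the calculus of variations [SY, M]. Part (a) follows by monotonicity (§5).

For part (b), we use a smooth potential to steer a hypothetical classical solution onto the singular one in finite time (§6). As in the Lebeau–Robbiano method [LR], low frequencies are controlled and high frequencies are dissipated.

## 2. Reduction to an ODE

Put $\theta=\gamma'/2$, $\varepsilon=1/n$ and $\varepsilon'=1/(rn)$. For $z\in\mathbb R^{2n}\setminus\{0\}$ let
$$s=Jz\cdot z/|z|^2\in[-1,1],\qquad \zeta=Jz-sz.$$
Then $Ds=2\zeta/|z|^2$, $\zeta\cdot z=0$, $|\zeta|^2=(1-s^2)|z|^2$ and $\operatorname{div}\zeta=-2ns$. Hence, for functions $\rho(s)$ and $b(s)$,
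$$\operatorname{div}\big(|z|^{-2\nu}(\rho z+b\zeta)\big)=2n|z|^{-2\nu}\big((1-\varepsilon\nu)\rho-L_\varepsilon b\big),\qquad L_\varepsilon b:=sb-\varepsilon(1-s^2)b'.\tag{2.1}$$

With $c_r=(2/r)^{1/(\gamma-1)}$, we look for
$$Du=c_r|z|^{-2\theta}(\rho z+b\zeta),\qquad m^r=2nc_r|z|^{-2\theta}e^{g(s)},\qquad\rho<0.\tag{2.2}$$
The first field is a gradient if $\rho'=(1-\theta)b$. Write $\rho z+b\zeta=az+bJz$, so that $a=\rho-sb$, and define
$$E=a^2+b^2+2sab=\rho^2+(1-s^2)b^2,\qquad \sigma=\frac{s(a^2+b^2)+2ab}{E}\in[-1,1],$$
$$A=E^{\gamma/2-1}\big[\gamma a\,h(\sigma)+2(b-\sigma a)h'(\sigma)\big],\qquad B=E^{\gamma/2-1}\big[\gamma b\,h(\sigma)+2(a-\sigma b)h'(\sigma)\big].$$
A direct computation gives
$$H^h(Du)=\frac{2c_r}{r}|z|^{-2\theta}E^{\gamma/2}h(\sigma),\qquad DH^h(Du)=\frac{2}{r|z|^2}(Az+BJz),$$
$$Dm+m\,DH^h(Du)=\frac{2m}{r|z|^2}(Rz+j\zeta),\qquad R:=A+sB-\theta,\quad j:=g'+B.$$
By (2.1), system (1.2) becomes the following system for $Y=(\rho,g,b,j)$:
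$$
\begin{aligned}
\rho'&=(1-\theta)b,\\
g'&=j-B,\\
L_\varepsilon b&=(1-\varepsilon\theta)\rho+e^g-\varepsilon' E^{\gamma/2}h(\sigma),\\
L_\varepsilon j&=(1-\varepsilon-\varepsilon'\theta)R+\varepsilon'(1-s^2)\,j\,(j-B).
\end{aligned}\tag{2.3}
$$
For given $h$, the quantities $E,\sigma,A,B,R$ depend only on $(s,\rho,b)$. The parameters $n$ and $r$ enter only through $\varepsilon$ and $\varepsilon'$.

It suffices to find a smooth $h$ close to $1/\gamma$ in $C^2$, and $Y\in C[-1,1]$ with $\rho<0$ solving (2.3) on $(-1,1)$. Indeed, $u$ and $m$ are then $C^1$ away from the origin. They solve (1.2) outside the two subspaces $\{s=\pm1\}$. These have codimension $n\ge2$, so they are removable for the divergence of a locally bounded field. Since $Du\ne0$ and $m>0$, elliptic regularity gives smoothness away from the origin.

## 3. The limit problem

For $\varepsilon=\varepsilon'=0$, system (2.3) reads
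$$\rho'=(1-\theta)b,\qquad a=-e^g,\qquad sg'=A-\theta,\qquad j=g'+B.\tag{3.1}$$
For $0<\kappa<1$, $K>0$ and $s<\kappa$, consider
$$b=K(\kappa-s)^{-\theta},\qquad a=-e^g=-\kappa b,\qquad \rho=-K(\kappa-s)^{1-\theta}.\tag{3.2}$$
This solves (3.1) exactly when $A=\theta\kappa/(\kappa-s)$ along it.

Whenever $a=-\kappa b$ and $b>0$, we have
$$\sigma=\sigma_0(s):=\frac{(1+\kappa^2)s-2\kappa}{1+\kappa^2-2\kappa s},\qquad A=bE^{\gamma/2-1}\big[2(1+\kappa\sigma)h'(\sigma)-\gamma\kappa h(\sigma)\big].\tag{3.3}$$
The map $\sigma_0$ is an increasing diffeomorphism of $[-1,1]$. Put $s_i=i\kappa/6$ for $i=1,\dots,5$.

**Lemma 3.** *Given $\eta>0$, there are $\kappa$, $K$ and $h_*\in C^\infty[-1,1]$ with $\|h_*-1/\gamma\|_{C^2}<\eta$ such that (3.1), with $h=h_*$, has a smooth solution $Y_*$ on $[-1,1]$ that satisfies $\rho_*<0$ and is given by (3.2) on $[-1,s_3]$.*

*Proof.* The quantity $A=A[h]$ is linear in $h$ and positively homogeneous of degree $\gamma-1$ in $(a,b)$. We take
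$$h=h_0+K^{1-\gamma}h_1+\delta h_2,$$
with the three pieces chosen as follows.

First let $h_0=(1+\kappa\sigma)^{\gamma/2}/\gamma$. Fix $\kappa\le1/(2\gamma)$ so small that $\|h_0-1/\gamma\|_{C^2}<\eta/2$. We have
$$A[h_0]=\big(E(1+\kappa\sigma)\big)^{\gamma/2-1}(a+\kappa b),$$
which vanishes along (3.2).

Next choose $h_1\in C^\infty[-1,1]$ so that $A[h_1]=\theta\kappa/(\kappa-s)$ along (3.2) with $K=1$, for $s\le s_5$. By (3.3) this is a nonsingular linear first-order ODE for $h_1$.

Finally let $h_2=-(\sigma-\sigma_0(s_4))_+^2$.

Then (3.2) solves (3.1) on $[-1,s_4]$. We show that this solution continues to $s=1$ if $\delta>0$ is small and $K$ is then taken large.

For $s>0$ use the positive unknowns $\varrho=-\rho/K$ and $P=a/\rho$. Let $\mathcal A_i(s,P)$ be the value of $A[h_i]$ at $(a,b)=(-P,(P-1)/s)$. Then (3.1) becomes
$$
\begin{aligned}
s(\log\varrho)'&=(1-\theta)(1-P),\\
s(\log P)'&=\Psi(s,\varrho,P):=(1-\theta)P-1+\varrho^{\gamma-1}\big[\mathcal A_1+K^{\gamma-1}(\mathcal A_0+\delta\mathcal A_2)\big].
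\end{aligned}\tag{3.4}
$$
The right sides are locally Lipschitz. Along (3.2), $P=\kappa/(\kappa-s)$. We use the barrier
$$\bar P(s)=\frac{\kappa}{\kappa-\min(s,s_5)}.$$

Along the graph of $\bar P$, on $[s_4,s_5]$, we have $\mathcal A_0=0$. There (3.3) and $\gamma\kappa\le1/2$ also give $\mathcal A_2\le-c(s-s_4)$. On $(s_5,1]$ we have $\mathcal A_0<0$, because $\mathcal A_0$ has the sign of $(\kappa-s)P-\kappa$. Since $\mathcal A_2<0$ near $s_5$, for each small $\delta>0$ there is $c>0$ with
$$(\mathcal A_0+\delta\mathcal A_2)(s,\bar P(s))\le-c(s-s_4)\quad\text{on }[s_4,1].$$
Fix such a $\delta$, small also compared with $\eta$.

As long as $P\le\bar P+1$, the first equation in (3.4) bounds $\varrho$, $1/\varrho$ and $\varrho'$ independently of $K$. It follows that
$$\Psi(s,\varrho(s),\bar P(s))-s(\log\bar P)'\le(C-c'K^{\gamma-1})(s-s_4),$$
with $C,c'>0$ independent of $K$. On $[s_4,s_5]$ this holds because (3.2) solves (3.4) with $\delta=0$, and its $\varrho$ differs from ours by $O(s-s_4)$. On $[s_5,1]$ it holds because $s-s_4\ge\kappa/6$.

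For large $K$, scalar comparison therefore gives $P\le\bar P$. Then $\log\varrho$ and $\log P$ have bounded derivatives, so the solution reaches $s=1$.

Finally, replace $h_2$ by a fine mollification that vanishes on $[-1,\sigma_0(s_3)]$. This change is small in $C^1$ and keeps $h_2''$ bounded. By continuous dependence in (3.4), the solution starting at $s_3$ still reaches $s=1$. ∎

## 4. Proof of Theorem 2

Fix the objects of Lemma 3. In this section, limits and the symbols $O$ and $o$ refer to $(\varepsilon,\varepsilon')\to(0,0)$, with no relation between the two parameters.

To the left of $s_1$ we prescribe $u$ and solve for $h$. To the right we prescribe $h$ and solve for $Y$. We then match the two solutions.

### 4.1. The left problem

**Lemma 4.** *There are $\hat h\in C^\infty[-1,1]$ and $\hat Y\in C[-1,1]$, with $\hat h\to h_*$ in $C^2$ and $\hat Y\to Y_*$ uniformly, such that on $[-1,s_2]$ the function $\hat Y$ solves (2.3) with $h=\hat h$, and $(\hat\rho,\hat b)=(\rho_*,b_*)$.*

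*Proof.* On $[-1,s_3]$ set $(\rho,b)=(\rho_*,b_*)$, so that $\sigma=\sigma_0$. The unknowns are $y=h\circ\sigma_0$ and $w=h'\circ\sigma_0$, related by $y'=\sigma_0'w$. Let $y_*,w_*$ correspond to $h_*$.

We have $A=A_0y+A_1w$ and $B=B_0y+B_1w$, with smooth coefficients depending only on $s$. From (3.3),
$$A_1>0,\qquad \frac{B_1}{A_1}=\frac{\kappa-s}{1-\kappa s}>0.\tag{4.1}$$

Let $\mathcal O$ denote any function of $(s,y,w)$ that tends to zero in $C^\infty$ on bounded sets. The third equation of (2.3) defines $g=g_*+\mathcal O$, with an error independent of $w$. The second then defines $j=g_*'+B_0y+B_1w+\mathcal O$. The fourth becomes
$$\varepsilon(1-s^2)(B_1+\mathcal O)w'+A_1(w-w_*)+A_0(y-y_*)=\mathcal O.$$
With $\varpi=(1-s^2)B_1/A_1$, this is
$$\varepsilon\varpi w'+w=w_*-\frac{A_0}{A_1}(y-y_*)+\mathcal O.\tag{4.2}$$
Multiply the last term by a fixed cutoff in $(y,w)$ that equals $1$ near the range of $(y_*,w_*)$.

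The function $\varpi$ is positive on $(-1,s_3]$, with $\varpi(-1)=0$ and $\varpi'(-1)=2$. So there is a smooth coordinate $t\in[0,1]$ on $[-1,s_3]$ in which $\varpi\partial_s=2t\partial_t$. The operator $1+2\varepsilon t\partial_t$ has the right inverse
$$S_\varepsilon f(t)=\int_0^1f(t\lambda^{2\varepsilon})\,d\lambda.$$
It does not increase $\sup e^{-\Lambda t}|f|$ for any $\Lambda\ge0$, nor $\|\partial_t^lf\|_\infty$ for any $l$. Also $S_\varepsilon w_*\to w_*$ uniformly.

Put $y=y_*(-1)+\int_{-1}^s\sigma_0'w$, and apply $S_\varepsilon$ to the right side of (4.2). For a fixed large $\Lambda$, this defines a $\frac12$-contraction of $w$ in the norm $\sup e^{-\Lambda t}|w|$. It moves $w_*$ by $o(1)$, so its fixed point tends uniformly to $w_*$, and the cutoff is inactive.

The Picard iterates $w_i$ starting from $w_*$ are uniformly bounded. If they are uniformly bounded in $C^{l-1}$, then
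$$\|\partial_t^lw_{i+1}\|_\infty\le C_l+\|\partial_w\mathcal O\|_\infty\|\partial_t^lw_i\|_\infty\le C_l+\tfrac12\|\partial_t^lw_i\|_\infty.$$
By induction on $l$, the fixed point is bounded in every $C^l$, uniformly in the parameters. By interpolation it tends to $w_*$ in $C^\infty$.

Use a fixed cutoff to join $y\circ\sigma_0^{-1}$ to $h_*$ between $\sigma_0(s_2)$ and $\sigma_0(s_3)$. This gives $\hat h$. Extend the solution continuously beyond $s_2$ as $Y_*$ plus a constant. This gives $\hat Y$. ∎

### 4.2. The right problem

Introduce the stretched variable $\xi$ by $s=s_1+\varepsilon\ell\xi$, where $\ell=(1-s_1^2)/s_1$. Choose $\psi_\tau\in C_c^\infty(0,1)$, linear in $\tau\in\mathbb R^2$, with
$$\int e^{-\xi}\psi_\tau\,d\xi=\tau_1,\qquad\int\xi e^{-\xi}\psi_\tau\,d\xi=\tau_2.$$
For $|\tau|\le1$ let $h^\tau=\hat h+\phi_\tau$, where
$$\phi_\tau(-1)=0,\qquad \phi_\tau'(\sigma_0(s))=\varepsilon^2\psi_\tau(\xi).$$
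Then $\phi_\tau=0$ on $[-1,\sigma_0(s_1)]$, and $\|\phi_\tau^{(i)}\|_\infty=O(\varepsilon^{3-i})$ for $i=0,1,2$. So $h^\tau\to h_*$ in $C^2$, and $\hat Y$ still solves (2.3) on $[-1,s_1]$ with $h=h^\tau$. All estimates below are uniform in $|\tau|\le1$.

On $C[s_1,1]$, the operator $L_\varepsilon$ has the right inverse
$$G_\varepsilon f(s)=\int_s^1\Big(\frac{1-t^2}{1-s^2}\Big)^{1/(2\varepsilon)}\frac{f(t)\,dt}{\varepsilon(1-t^2)},\qquad G_\varepsilon f(1)=f(1).$$
This is the average of $f(t)/t$ against a probability measure on $[s,1]$ whose mass beyond $t$ is
$$\Big(\frac{1-t^2}{1-s^2}\Big)^{1/(2\varepsilon)}\le e^{-s_1(t-s)/\varepsilon}.\tag{4.3}$$
Hence $G_\varepsilon f\in C[s_1,1]$, and $G_\varepsilon f\to f/s$ uniformly for fixed $f$. With $\|f\|_\Lambda=\sup_{[s_1,1]} e^{-\Lambda(s-s_1)}|f|$, we also get
$$\|G_\varepsilon f\|_\Lambda\le\frac2{s_1}\|f\|_\Lambda\qquad\text{for }0\le\Lambda\le\Lambda_\varepsilon:=\frac{s_1}{2\varepsilon}.$$

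In the right sides of (2.3), with $h=h^\tau$, truncate each component of $Y(s)$ to an interval of fixed small radius around the same component of $Y_*(s)$. The right sides are then bounded and uniformly Lipschitz in $Y$.

Define a map $\mathcal T_\tau$ on $C([s_1,1];\mathbb R^4)$ as follows. Integrate the first two right sides from the initial values $\hat\rho(s_1)$ and $\hat g(s_1)$, and apply $G_\varepsilon$ to the last two.

If two inputs differ by $\delta Y$, the outputs differ in $\|\cdot\|_\Lambda$ by at most
$$
\begin{array}{ll}
C\Lambda^{-1}\|\delta Y\|_\Lambda&\text{in }\rho\text{ and }g,\\
C(\|\delta\rho\|_\Lambda+\|\delta g\|_\Lambda)+o(1)\|\delta Y\|_\Lambda&\text{in }b,\\
C(\|\delta\rho\|_\Lambda+\|\delta b\|_\Lambda)+o(1)\|\delta Y\|_\Lambda&\text{in }j.
\end{array}
$$
Fix $\lambda>0$ small and then $\Lambda_0$ large. For every $\Lambda\in[\Lambda_0,\Lambda_\varepsilon]$, the map $\mathcal T_\tau$ is a $\frac12$-contraction in the norm
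$$\|\rho\|_\Lambda+\|g\|_\Lambda+\lambda\|b\|_\Lambda+\lambda^2\|j\|_\Lambda.$$
Its fixed point $Y_\tau$ is independent of $\Lambda$ and continuous in $\tau$.

Since $\mathcal T_\tau Y_*\to Y_*$ uniformly, the choice $\Lambda=\Lambda_0$ shows that $Y_\tau\to Y_*$ uniformly. So the truncation is inactive, $\rho_\tau<0$, and $Y_\tau$ solves (2.3) on $[s_1,1)$.

### 4.3. Matching

Now let $\delta Y=Y_\tau-\hat Y$. By construction $\delta\rho(s_1)=\delta g(s_1)=0$. We choose $\tau$ so that also $\delta b(s_1)=\delta j(s_1)=0$. The $O$ and $o$ estimates below are in the norm $\|\cdot\|_{\Lambda_\varepsilon}$.

On $[s_1,s_2]$, the first two components of $\mathcal T_0\hat Y-\hat Y$ vanish, and the last two solve $L_\varepsilon w=0$. On $[s_2,1]$ all four are bounded. By (4.3),
$$\mathcal T_0\hat Y-\hat Y=O(e^{-c/\varepsilon}).$$
Hence $\mathcal T_\tau\hat Y-\hat Y=O(\varepsilon^2)$, and contraction gives $\delta Y=O(\varepsilon^2)$.

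We improve this using $\delta Y=\mathcal T_\tau Y_\tau-\mathcal T_0\hat Y+O(e^{-c/\varepsilon})$. Integration gains a factor $\varepsilon$, so $\delta\rho$ and $\delta g$ are $O(\varepsilon^3)$. The third equation of (2.3) contains neither $j$ nor $h'$, so it gives $\delta b=O(\varepsilon^3)$. The first then gives $\delta\rho=O(\varepsilon^4)$.

Put $\alpha=A_1(s_1)+s_1B_1(s_1)$ and $\beta=B_1(s_1)$. By (4.1), $\alpha>0$. Since $R$ and $B$ depend on $Y$ only through $(\rho,b)$, we obtain
$$\delta j=\varepsilon^2\alpha\,G_\varepsilon\psi_\tau+o(\varepsilon^2),\qquad \delta g=\int_{s_1}^s(\delta j-\varepsilon^2\beta\psi_\tau)+o(\varepsilon^3),\qquad \delta b=G_\varepsilon(e^{g_*}\delta g)+o(\varepsilon^3).$$

In the variable $\xi$, the kernel of $G_\varepsilon$ tends to $s_1^{-1}e^{\xi-\xi'}1_{\xi'>\xi}$. Its tails are uniformly negligible, because the decay rate in (4.3) is twice the growth rate allowed by the norm. Therefore, locally uniformly in $\xi$,
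$$\varepsilon^{-2}\delta j\to\mathsf j(\xi):=\frac\alpha{s_1}\int_\xi^\infty e^{\xi-\xi'}\psi_\tau(\xi')\,d\xi',\qquad \varepsilon^{-3}\delta g\to\ell\int_0^\xi(\mathsf j-\beta\psi_\tau).$$
Evaluating at $s_1$ and using Fubini's theorem,
$$\big(\varepsilon^{-2}\delta j(s_1),\ \varepsilon^{-3}\delta b(s_1)\big)\longrightarrow\Big(\frac{\alpha\tau_1}{s_1},\ \frac{\ell e^{g_*(s_1)}}{s_1}\Big(\frac{\alpha\tau_2}{s_1}-\beta\tau_1\Big)\Big)$$
uniformly for $|\tau|\le1$.

The limit is an invertible linear map of $\tau$. By Brouwer's theorem, the left side vanishes at some $\tau$ once $\varepsilon$ and $\varepsilon'$ are small. For this $\tau$, the functions $\hat Y|_{[-1,s_1]}$ and $Y_\tau$ join to form a solution of (2.3) with $h=h^\tau$. By §2, Theorem 2 follows. ∎

## 5. Proof of Theorem 1(a)

The auxiliary letters of §§2–4 are now free for other uses.

**The Hamiltonian.** Let $n=\lfloor d/2\rfloor$, so that $n\ge N/3$ and $rn\ge N/3$. Take $N$ so large that Theorem 2 applies, with a small multiple of $\eta$ in place of $\eta$, and that
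$$\gamma'+\gamma'/r+2<2n.\tag{5.1}$$
If $d$ is odd, add a zero row and column to $J$ and extend the solution independently of $x_d$.

Let $\chi$ be a fixed smooth function that vanishes near $0$ and equals $1$ on $[1,\infty)$. Set
$$H(p)=H_\gamma(p)+\chi(|p|)\big(H^h(p)-|p|^\gamma/\gamma\big).$$
The Hessian of the second term has operator norm at most $C_\gamma\|h-1/\gamma\|_{C^2}(1+|p|)^{\gamma-2}$, with $C_\gamma$ independent of $d$. This gives (1.1).

Also $H=H^h$ for $|p|\ge1$. Since $|Du|\to\infty$ as $z\to0$, the solution of Theorem 2 solves (1.2) with Hamiltonian $H$ for small $|z|$. From now on constants may depend on $d$, $r$ and $H$.

**Transfer to the torus.** Let $z$ be the first $2n$ coordinates, and let $\Sigma=\{z=0\}\subset\mathbb T^d$. By cutting off at a small radius, choose periodic functions $\bar u(z)$ and $m_*(z)>0$ that are smooth off $\Sigma$, agree with the singular solution near $\Sigma$, and satisfy $\int m_*=1$. Then
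$$m_*\asymp\operatorname{dist}(\cdot,\Sigma)^{-\gamma'/r}\in L^{1+r},\qquad \bar u\ge-C,\qquad |\bar u|+|D^2\bar u|+(1+|D\bar u|)^\gamma\le Cm_*^r.\tag{5.2}$$
The lower bound on $\bar u$ comes from $z\cdot Du<0$. By (5.1), the boundary terms on thin tubes around $\Sigma$ tend to zero in all integrations by parts below.

Let $\mathcal Lf=\Delta f+\operatorname{div}(f\,DH(D\bar u))$. The function $\mathcal Lm_*$ is smooth, vanishes near $\Sigma$ and has mean zero. Since $\mathbb T^d\setminus\Sigma$ is connected, there is a smooth field $\mathbf b$, vanishing near $\Sigma$, with $\operatorname{div}(m_*\mathbf b)=-\mathcal Lm_*$. The function
$$V=-\Delta\bar u+H(D\bar u)+\mathbf b\cdot D\bar u-m_*^r$$
vanishes near $\Sigma$, so it is smooth. Thus $(\bar u,m_*)$ solves (E) in distributions with $\lambda=0$. It has the stated properties by (5.2).

**Monotonicity.** For two pairs $(u,m)$ and $(\bar u,\bar m)$, put
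$$v=u-\bar u,\qquad\mu=m-\bar m,\qquad\omega=(1+|Du|+|D\bar u|)^{\gamma-2}.$$
With $\mathcal B(p,p')=H(p)-H(p')-DH(p')\cdot(p-p')$, define the Lasry–Lions density
$$Q=m\,\mathcal B(D\bar u,Du)+\bar m\,\mathcal B(Du,D\bar u)+(m^r-\bar m^r)\mu.$$
By (1.1),
$$Q\ge c(m+\bar m)\,\omega|Dv|^2+c(m+\bar m)^{r-1}\mu^2,\qquad |DH(Du)-DH(D\bar u)|\le C\omega|Dv|.\tag{5.3}$$

Suppose $(\lambda,u,m)$ is a classical solution of (E), and take $\bar m=m_*$. Test the difference of the first equations with $\mu$, and the difference of the second equations with $v$. The terms containing $\mathbf b$ cancel and $\lambda\int\mu=0$, so $\int Q=0$. Hence $m=m_*$, which is unbounded. This is a contradiction. ∎

## 6. Proof of Theorem 1(b)

Keep $H$, $\bar u$, $m_*$ and $\mathcal L$ from §5. Suppose that (P) has a classical solution for every horizon and all smooth data as in the statement. We translate time and work on intervals $[-T,T]$. Call a sequence *rapidly decreasing* if it is $O(k^{-l})$ for every $l$.

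### Step 1. A reference solution with flat error

For $i\ge1$, the functions $\mathcal L^im_*$ are smooth, have mean zero, and vanish on a common neighbourhood of $\Sigma$. Borel's construction gives $\bar m(x,t)$ such that $\bar m-m_*$ has these same three properties and
$$\partial_t^i\bar m(\cdot,0)=\mathcal L^im_*\quad\text{for all }i\ge0.$$
For small $|t|$ we have $m_*/2\le\bar m\le2m_*$, and the functions
$$e=\bar m_t-\mathcal L\bar m,\qquad \bar V=-\Delta\bar u+H(D\bar u)-\bar m^r$$
are smooth. The error $e$ has spatial mean zero and vanishes to infinite order at $t=0$. So
$$e_k:=\sup_{|t|\le1/k}\|e(t)\|_\infty$$
is nonincreasing and rapidly decreasing.

Let $\mathcal M$ be the Hardy–Littlewood maximal operator in $x$. By (5.1) and (5.2), $m_*$ and $m_*^r$ are $A_1$ weights and $m_*^{r-1}$ is an $A_2$ weight. Thus [S, Ch. V]
$$\mathcal M\bar m\le C\bar m,\qquad \mathcal M(\bar m^r)\le C\bar m^r,\qquad \int\bar m^{r-1}(\mathcal Mf)^2\le C\int\bar m^{r-1}f^2.\tag{6.1}$$

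### Step 2. The data and the potential

Three parameters will be fixed in Step 6: a large integer $k_0$, a rapidly decreasing sequence $\delta_k\in(0,1]$ for $k\ge k_0$, and a small $\iota>0$. All constants below are independent of these parameters and of $k$.

Let $T=1/k_0$. The initial density $m_0$ and terminal cost $u_T$ are the mollifications of $\bar m(-T)$ and $\bar u$ at scale $\iota$. Put
$$I_k=\Big\{\tfrac1{k+1}\le|t|\le\tfrac1k\Big\},\qquad \Lambda_k=2k^{(d+2)/r},\qquad \ell_k=\frac1{k^2\Lambda_k},\qquad \tau_k=k^{-4}\ell_k^{2d+4}.$$
For smooth $w(x,t)$ define
$$[w]_k=\sum_{\alpha\in\mathbb N^{d+1}}\frac{\tau_k^{|\alpha|}}{(\alpha!)^3}\|\partial^\alpha w\|_\infty.$$
By Leibniz's rule, $[ww']_k\le[w]_k[w']_k$.

Let $\mathcal K_k$ be the set of smooth functions supported in $\mathbb T^d\times I_k$ with $[w]_k\le\delta_k$. Let $\mathcal K$ be the set of sums $W=\sum_{k\ge k_0}W_k$ with $W_k\in\mathcal K_k$. This set is convex and compact in the uniform norm, and its elements satisfy $|W|\le1$. They are smooth, including at $t=0$, because $\delta_k$ is rapidly decreasing and $\tau_k^{-1}$ grows polynomially.

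For $W\in\mathcal K$, let $(u_W,m_W)$ be the classical solution with potential $\bar V+W$. The Lasry–Lions computation gives
$$\iint(m_W^r-m_{W'}^r)(m_W-m_{W'})\le4T\|W-W'\|_\infty.$$
So $W\mapsto m_W$ is well defined and continuous into $L^1$. The correspondence
$$W\mapsto\operatorname*{argmax}_{W'\in\mathcal K}\iint W'(m_W-\bar m)$$
therefore has closed graph and nonempty convex values. On a compact convex set such a correspondence has a fixed point, by the Kakutani–Fan–Glicksberg theorem.

Take a fixed point $W$, write $(u,m)=(u_W,m_W)$, and define $v,\mu,\omega,Q$ as in §5. Each $W_k$ maximizes $\iint w\mu$ over the symmetric set $\mathcal K_k$. Hence
$$\Pi_k:=\iint W_k\mu\ge0,\qquad \Big|\iint w\mu\Big|\le\frac{[w]_k}{\delta_k}\,\Pi_k\tag{6.2}$$
for all $w$ supported in $\mathbb T^d\times I_k$ with $[w]_k<\infty$. Set
$$\mathcal D(t)=\int Q\,dx,\qquad X_k=\int_{I_k}\mathcal D\,dt+\Pi_k,\qquad \mathcal E_k=\sum_{i\ge k}X_i.$$
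We shall choose the parameters so that $\mathcal E_k$ is rapidly decreasing.

### Step 3. Basic inequalities

Let $F=m\,DH(Du)-\bar m\,DH(D\bar u)$, so that
$$\mu_t=\Delta\mu+\operatorname{div}F-e.\tag{6.3}$$
By (5.3), for $\Lambda\ge1$,
$$m^{1+r}\le CQ\ \text{ on }\{m>2\bar m\},\qquad \bar m^{r-1}\mu^2\le C\Lambda Q\ \text{ on }\{m\le\Lambda\bar m\}.\tag{6.4}$$
Where $|Dv|>1+|D\bar u|$ we have $\omega\asymp|Dv|^{\gamma-2}$. Elsewhere $\omega\asymp(1+|D\bar u|)^{\gamma-2}$, so $c\bar m^{-r}\le\omega\le C\bar m^r$ by (5.2). Splitting into these cases and using (5.3) and (6.4) gives
$$
\begin{aligned}
|Dv|&\le C\big(\bar m^{(r-1)/2}Q^{1/2}+Q/\bar m\big),\\
|\mu|+|F|\le C\big(\bar m^r|\mu|+m\omega|Dv|\big)&\le C\big(\bar m^{(r+1)/2}Q^{1/2}+Q\big),\\
m^{1+r}+m|Du|^\gamma&\le C\big(\bar m^{1+r}+Q\big).
\end{aligned}\tag{6.5}
$$
In particular, at each time,
$$\|Dv\|_1+\|\mu\|_1+\|F\|_1\le C(\mathcal D^{1/2}+\mathcal D).\tag{6.6}$$

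For $\Phi(t)=\int v\mu\,dx$, the Lasry–Lions identity reads
$$-\Phi'=\mathcal D+\int W\mu+\int ve.$$
Since $e$ has mean zero, $|\int ve|\le C\|e\|_\infty\|Dv\|_1$. For large $k_0$, (6.6) therefore yields
$$\tfrac12\mathcal D+\int W\mu\le-\Phi'+C\|e(t)\|_\infty^2.\tag{6.7}$$

Let $q=1+1/r$. The potential is bounded, and $H$ and $u_T$ are bounded below. So the maximum principle gives, for $t<t'\le T$,
$$-C\le u(t)\le C+e^{(t'-t)\Delta}u(t')+\int_t^{t'}e^{(s-t)\Delta}m^r(s)\,ds.\tag{6.8}$$
Taking $t'=T$ and using (5.2) and (6.5),
$$\sup_t\|u(t)\|_q\le C(1+\mathcal E_{k_0}).\tag{6.9}$$

### Step 4. The total energy is small

Fix $k_0$ and let $\iota\to0$. Since $m_0\to\bar m(-T)$ in $L^{1+r}$, (6.9) gives $|\Phi(-T)|\le o(1)(1+\mathcal E_{k_0})$.

By (5.2), $\phi=u_T-\bar u$ tends to zero in $W^{2,q}\cap W^{1,\gamma q}$. The equation for $m$ gives
$$\Phi(T)=\int\phi\,(m_0-\bar m(T))+\iint m\big(\Delta\phi-DH(Du)\cdot D\phi\big).$$
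The term containing $D\phi$ is bounded by
$$\Big(\iint m|DH(Du)|^{\gamma'}\Big)^{1/\gamma'}\|m\|_{1+r}^{1/\gamma}\,\|D\phi\|_{\gamma q},$$
with space-time norms. So Hölder's inequality and (6.5) give $|\Phi(T)|\le o(1)(1+\mathcal E_{k_0})$.

Integrating (6.7) over $[-T,T]$, we conclude that
$$\mathcal E_{k_0}\le C_0e_{k_0}^2+o(1)\qquad\text{as }\iota\to0.\tag{6.10}$$

### Step 5. A hole-filling inequality

**Claim.** *There are $C_1\ge\max(C_0,1)$ and $M>0$ such that, if $\mathcal E_{k_0}\le1$, then for all $k\ge k_0$,*
$$\mathcal E_{k+1}\le C_1\Big(1+\frac{k^M\mathcal E_k^{1/2}}{\delta_k}\Big)X_k+C_1e_k^2.\tag{6.11}$$

Let $L_k=1/(3k(k+1))$. We use three auxiliary functions:

* an even cutoff $\psi_k(t)\in[0,1]$, equal to $1$ for $|t|\le\frac1{k+1}+L_k$ and to $0$ for $|t|\ge\frac1k-L_k$;
* a radially nonincreasing spatial mollifier $\varphi_k$ of radius $\ell_k$;
* a nonnegative even time mollifier $\chi_k$ of radius $\tau_k$.

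Build them by rescaling fixed functions that satisfy $|\partial^\alpha f|\le C^{|\alpha|+1}(\alpha!)^2$, as the standard bump function does. Then
$$|\psi_k'|\le Ck^2,\qquad[\psi_k]_k\le C,\qquad[\chi_k\varphi_k]_k\le C\tau_k^{-1}\ell_k^{-d}.$$
The $L_k$-neighbourhood of $S_k=\operatorname{supp}\psi_k'$ lies in $I_k$, and $\tau_k<L_k$.

Multiply (6.7) by $\psi_k$ and integrate. By (6.2), $|\iint\psi_kW_k\mu|\le C\Pi_k$. Hence
$$\tfrac12\mathcal E_{k+1}\le\int\psi_k'\Phi\,dt+CX_k+Ce_k^2.\tag{6.12}$$
Put $\tilde v=v-\int v\,dx$, $v^\sharp=v-\varphi_k*v$ and $\mu_k=\varphi_k*\mu$. Since $\mu$ has mean zero,
$$\int\psi_k'\Phi=\underbrace{\iint\psi_k'v^\sharp\mu}_{Z_1}+\underbrace{\iint\psi_k'\tilde v\,(\mu_k-\chi_k*\mu_k)}_{Z_2}+\underbrace{\iint\big(\chi_k*\varphi_k*(\psi_k'\tilde v)\big)\mu}_{Z_3}.$$

*The term $Z_1$ on $G=\{m\le\Lambda_k\bar m\}$.* The function $|v^\sharp|$ is at most $\ell_k$ times the convolution of $|Dv|$ with a radially nonincreasing probability kernel. Also $\mathcal M(1_G\mu)\le C\Lambda_k\bar m$. So (6.1), (6.4) and (6.5) give, at each time,
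$$\int_G|v^\sharp\mu|\le\ell_k\int|Dv|\,\mathcal M(1_G\mu)\le C\ell_k\Lambda_k\mathcal D=Ck^{-2}\mathcal D.$$
This part of $Z_1$ is at most $CX_k$.

*The term $Z_1$ off $G$.* For $t\in S_k$, use (6.8) with $t'=t+L_k$. By (6.9), $e^{L_k\Delta}u(t')\le Ck^d$. Split $m^r\le C\bar m^r+m^r1_{\{m>2\bar m\}}$, and bound the heat flow of $\bar m^r$ by (6.1). This gives
$$|v|\le Ck^d\bar m^r+U,\qquad U(t):=\int_t^{t+L_k}e^{(s-t)\Delta}\big(m^r1_{\{m>2\bar m\}}\big)(s)\,ds.$$
By (6.4) and Minkowski's inequality,
$$\|U\|_{L^q(\mathbb T^d\times S_k)}\le Ck^{-2}X_k^{1/q}.$$
By (6.1) again, $|v^\sharp|\le Ck^d\bar m^r+U+\varphi_k*U$. Off $G$ we have $|\mu|\le m$, $k^{d+2}\bar m^r\le m^r$ and $m^{1+r}\le CQ$. So this part of $Z_1$ is at most
$$CX_k+CX_k^{1/q}X_k^{1/(1+r)}\le CX_k.$$

*The term $Z_2$.* By Poincaré's inequality, (6.6) and (6.9),
$$\|\tilde v(t)\|_1\le C\min\{1,\mathcal D^{1/2}+\mathcal D\}\le C\mathcal D^{1/2}.\tag{6.13}$$
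By (6.3), (6.6) and $X_k\le1$,
$$\int_{I_k}\|\partial_t\mu_k\|_\infty\,dt\le C\ell_k^{-d-2}(X_k^{1/2}+e_k).$$
Since $\|(\mu_k-\chi_k*\mu_k)(t)\|_\infty\le\int_{t-\tau_k}^{t+\tau_k}\|\partial_t\mu_k\|_\infty$, Young's convolution inequality gives
$$\|\mu_k-\chi_k*\mu_k\|_{L^2(S_k;L^\infty)}\le C\tau_k^{1/2}\ell_k^{-d-2}(X_k^{1/2}+e_k)=Ck^{-2}(X_k^{1/2}+e_k).$$
Together with (6.13), this yields $|Z_2|\le C(X_k+e_k^2)$.

*The term $Z_3$.* The function $w=\chi_k*\varphi_k*(\psi_k'\tilde v)$ is supported in $\mathbb T^d\times I_k$. By (6.13),
$$[w]_k\le C\tau_k^{-1}\ell_k^{-d}k^2X_k^{1/2}\le Ck^M\mathcal E_k^{1/2}$$
for some $M=M(d,r)$. So (6.2) gives $|Z_3|\le Ck^M\mathcal E_k^{1/2}X_k/\delta_k$.

Inserting these bounds in (6.12) proves the claim.

### Step 6. Conclusion

Define
$$B_1=1,\qquad B_{k+1}=\frac{2C_1}{1+2C_1}B_k+C_1e_k^2,\qquad \delta_k=k^MB_k^{1/2}.$$
Both sequences are positive and rapidly decreasing, and $B_k>C_0e_k^2$ for $k\ge2$. Fix $k_0$ large enough for the previous steps and so that $\delta_k\le1$ for $k\ge k_0$. By (6.10), we can then fix $\iota$ so that $\mathcal E_{k_0}\le B_{k_0}\le1$.

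If $\mathcal E_k\le B_k$, then (6.11) gives
$$\mathcal E_{k+1}\le2C_1(\mathcal E_k-\mathcal E_{k+1})+C_1e_k^2,$$
and hence $\mathcal E_{k+1}\le B_{k+1}$. By induction, $\mathcal E_k$ is rapidly decreasing.

On the other hand, the classical solution $m$ is bounded, while $\bar m\ge m_*/2$ is unbounded near $\Sigma$. So there is $c'>0$ with
$$\mathcal D(t)\ge\int(m^r-\bar m^r)(m-\bar m)\,dx\ge c'\quad\text{for all }t\in[-T,T].$$
This gives $\mathcal E_k\ge2c'/k$, a contradiction. Theorem 1 is proved. ∎
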